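\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title{Definable Subgroups of Free Partially Commutative Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\tB}{\widetilde B}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the free partially commutative group (right-angled Artin group) of a finite graph $\Gamma$. Duncan, Kazachkov and Remeslennikov determined the centralisers of $G$, which are the subgroups defined by commutation equations. We determine the subgroups defined by arbitrary first-order formulas with parameters. Up to conjugacy they are the finite index subgroups of canonical quasiparabolic subgroups which satisfy explicit conditions on the closed sets of $\Gamma$. In particular, every definable subgroup is a finitely generated partially commutative group and has finite index in a product of pairwise commuting centralisers.
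\end{abstract}

\tableofcontents

\section{Preliminaries}

This section fixes notation, recalls the theorem of \cite{DKR} which is to be extended, and sets out our model theoretic conventions.

Let $\Gamma$ be a finite simple graph on a set $X$, and let $G$ be the group generated by $X$ in which adjacent vertices commute. For $Y\subseteq X$ put $G(Y)=\la Y\ra$. The conjugates of these subgroups are the \emph{parabolic} subgroups. A shortest word for $g\in G$ is a \emph{minimal form}, and $\alpha(g)$ is the set of vertices occurring in it. We write $u\circ v$ for a product in which lengths add. An element is \emph{cyclically minimal} if no conjugate is shorter, and is a \emph{root element} if it is not a proper power.

A set $Y\subseteq X$ is called \emph{connected} if it spans a connected subgraph of the \emph{complement} of $\Gamma$, and the \emph{components} of $Y$ are taken in the same sense. Let $Y^\perp$ be the set of vertices equal or adjacent to every vertex of $Y$, and put $\cl(Y)=Y^{\perp\perp}$. The sets $Y^\perp$ are the \emph{closed} sets. They form a lattice, with intersection as meet, and the centraliser of $Y$ is $G(Y^\perp)$.

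The following facts are standard; see \cite{DK,DKR}. Roots in $G$ are unique, so no non-trivial element is conjugate to its inverse. If $w$ is a cyclically minimal root element and $V=\alpha(w)$ is connected with $|V|\ge2$, then
\begin{equation}\label{eq:cent}
C(w)=\la w\ra\times G(V^\perp),\qquad C(C(w))=\la w\ra\times G(\cl(V)\cap V^\perp).
\end{equation}
The letters of a word representing $1$ can be grouped into mutually inverse pairs, so that pairs which interlace involve adjacent vertices. Two letters of a minimal subword are never paired. In particular, if $g_1g_2g_3=1$ then $g_i=h_i\circ h_{i+1}^{-1}$ for suitable $h_i$, with indices modulo $3$.

Intersections of parabolic subgroups are parabolic \cite[Section 2.2]{DKR}. We also need the following case of a theorem of Minasyan and Osin.

\begin{lem}[{\cite[Theorem 6.16]{MO}}]\label{lem:MO}
Let $V$ be connected with $|V|\ge2$. If a subgroup of $G(V)$ lies in no proper parabolic subgroup of $G(V)$, then it contains an element with the same property.
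\end{lem}

A \emph{canonical quasiparabolic subgroup in standard form} is a subgroup
\[
Q=\la w_1\ra\times\dots\times\la w_k\ra\times G(Y),
\]
where the $w_i$ are cyclically minimal root elements, each $\alpha(w_i)$ is connected with at least two vertices, and the sets $\alpha(w_1),\dots,\alpha(w_k),Y$ commute with one another. Put $W=\alpha(w_1\cdots w_k)$. The main theorem of Duncan, Kazachkov and Remeslennikov \cite[Section 3.3]{DKR} states that the centralisers of $G$ are the conjugates of those $Q$ for which $Y$ is closed both in $\Gamma$ and in the full subgraph on $W^\perp\setminus W$.

A subgroup is \emph{definable} if it is the set of solutions of a first-order formula, in the language of groups, with parameters in $G$. Centralisers are the simplest examples. Theorem \ref{thm:main} below describes all the definable subgroups, for every $\Gamma$ and with no restriction on the formula.

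For free groups this is a problem of Malcev. Kharlampovich and Myasnikov \cite{KM2}, and Perin, Pillay, Sklinos and Tent \cite{PPST}, proved that proper definable subgroups of torsion-free hyperbolic groups are cyclic; the free case had been announced by Bestvina and Feighn. These proofs rest on the solution of Tarski's problem \cite{KM1,Se} and its extension to hyperbolic groups. For partially commutative groups, Casals-Ruiz and Kazachkov \cite{CK} analysed the positive theory. With de la Nuez Gonz\'alez \cite{CKN} they showed that a part of $\Gamma$, together with its vertex groups, is interpretable in $G$. Andr\'e and Fruchter \cite{AF} treat $\forall\exists$-formulas over acylindrically hyperbolic groups.

Our proof does not use these results. Its main step, Theorem \ref{thm:cert}, says that the truth of a formula at a tuple of words is controlled by finitely many coincidences of subwords. The tools descend from the canonical representatives of Rips and Sela \cite{RS}, the normal forms of Diekert and Muscholl \cite{DM}, Makanin's generalised equations \cite{Ma} and Stallings folds \cite{St}. Along the way we obtain an elementary embedding (Corollary \ref{cor:elem}) which, for free groups in the language of groups, is due to \cite{KM1,Se}. Its use in Lemma \ref{lem:contains}(ii) follows an idea of \cite{PPST}.

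We code all our countable objects in the structure $(\mathrm{HF},\in)$ of hereditarily finite sets, and fix a special elementary extension $\cU$ whose cardinality has uncountable cofinality \cite[Section 10.4]{Ho}. Objects definable in $\cU$ with parameters are \emph{internal}, and $A^*$ is the interpretation in $\cU$ of a standard object $A$. Besides transfer we use two properties.
\begin{itemize}
\item \emph{Saturation.} A countable family of internal sets with the finite intersection property has a common point. Hence an internal set covered by a countable directed family of internal sets lies in one of them.
\item \emph{Homogeneity.} In $\cU$, and in each structure $A^*$, finite tuples of the same type are conjugate under an automorphism, which need not be internal.
\end{itemize}
From Section \ref{sec:patterns} on, words, graphs, free groups and products are internal, so their lengths or ranks may be infinite integers. The word \emph{finite} always means finite in the standard sense.

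\section{Canonical Words}\label{sec:words}

In this section we represent group elements by words which cancel as in a free group, up to a bounded error. Fix a connected set $U$ with $|U|\ge 2$ and put $B=G(U)$. Fix also a family of subsets of $U$, called \emph{narrow}, which is closed under taking subsets, contains $x^\perp\cap U$ for each $x\in U$, and does not contain $U$. A word, or a set of letters, is narrow if the vertices occurring in it form a narrow set. Let $S$ be the union of the $G(Y)$ with $Y$ narrow, and let $\|g\|$ be word length with respect to $S$. This is a variant of the star length of \cite{KK}. Here \emph{bounded} means bounded in terms of $U$ alone.

\subsection{Levels}

Order the letters (that is, the occurrences of generators) of a minimal form of $g$ by the transitive closure of the relation ``$p$ precedes $q$ and their vertices are not adjacent''. Left divisors of $g$ correspond to lower sets of this order. Given a minimal form, the \emph{distance} between two letters is $\|h\|$, where $h$ is the subword strictly between them.

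\begin{lem}\label{lem:norm}
If $p$ precedes $q$ at distance at least $3$, then $p<q$. Moreover $\|u\|,\|v\|\le\|u\circ v\|$ and $\|u\|+\|v\|\le\|u\circ v\|+4$.
\end{lem}
\begin{proof}
Suppose $p\not<q$. The intervening letters which are not above $p$ commute with $p$, and can be moved to the left of the others, which commute with $q$. So the distance is at most $2$.

Let $n=\|u\circ v\|$. After cancellation, $u\circ v=s_1\circ\dots\circ s_n$ with $s_i\in S$. Let $s_j$ be the first factor meeting $v$ and $s_k$ the last meeting $u$. Then $\|u\|\le k$ and $\|v\|\le n-j+1$. No letter of $v$ is below a letter of $u$, so $k-j-1\le2$ by the first part.
\end{proof}

For each letter $q$ of $g$ consider the lower set
\[
\lambda(q)=\{p\le q:\text{ the interval }[p,q]\text{ is not narrow}\},
\]
and the complement of the upper set defined dually. Call all these lower sets \emph{cuts}. The \emph{height} of a letter is the number of distinct cuts not containing it. Grouping the letters by increasing height gives a factorisation $g=c_1\circ\dots\circ c_n$, whose factors are the \emph{levels} of $g$. The levels of $g^{-1}$ are $c_n^{-1},\dots,c_1^{-1}$.

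\begin{lem}\label{lem:levels}
There is a constant $\kappa$ with the following properties.
\begin{enumerate}[(i)]
\item Every level $c$ has $\|c\|\le\kappa$.
\item If $g=u\circ h\circ v$, then $h$ meets at most $\kappa(\|h\|+1)$ levels of $g$.
\item If $g=u\circ h\circ v$, then the levels of $h$, other than the first $\kappa$ and the last $\kappa$, are consecutive levels of $g$, preceded exactly by $u$ and the earlier levels of $h$. The first $\kappa$ need not be excluded if $u=1$, nor the last $\kappa$ if $v=1$.
\end{enumerate}
\end{lem}
\begin{proof}
If $p$ precedes $q$ at distance at least $8$, the intervening subword is $h_1h_2h_3$ with $\|h_1\|=\|h_3\|=3$ and $\|h_2\|\ge2$. Then $h_2$ lies in $[p,q]$, so $p\in\lambda(q)$ and $p$ has smaller height than $q$. Thus a cut defined by $q$ differs from the prefix ending at $q$ only within distance $8$ of $q$, and there it is determined locally. It follows that the comparison of the heights of two nearby letters depends only on a subword extending a bounded distance beyond them. It also follows that (i) holds.

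Let $q$ range over a narrow subword $s$. Then $\lambda(q)$ consists of letters $p$ preceding $s$. For such $p$, the vertices occurring in $[p,q]$ depend on $q$ only through the set of pairs of vertices labelling letters $r\le r'\le q$ of $s$. So $\lambda(q)$ takes at most $2^{|U|^2}$ values, and likewise for the dual cuts. A cut separating two letters of $h$ is defined by a letter in $h$ or within distance $8$ of it. This gives (ii).

By (ii), once boundedly many levels are removed from each end of $h$, the remaining letters are as far as we wish from $u$ and $v$. Now (iii) follows from the first paragraph.
\end{proof}

Fix $r$ large compared with $\kappa$, and pad the sequence of levels of each element of $B$ with $r$ blanks at both ends. A \emph{$B$-letter} is a window of $2r+1$ consecutive entries of such a sequence, with non-blank centre. Its \emph{value} is its centre, and its inverse is obtained by reversing the window and inverting the entries. A word in $B$-letters is \emph{legal} if consecutive windows overlap in $2r$ entries. A non-empty legal word thus consists of a sequence of centres, with a left and a right \emph{context} of $r$ entries each. An end is \emph{free} if its context is blank. The value $\bar w$ of a word $w$ is the product of the values of its letters.

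\begin{lem}\label{lem:legal}
\begin{enumerate}[(i)]
\item A non-empty legal word has non-trivial value, and is determined by its value and its contexts.
\item If $w_1,w_2,w_3$ are legal and $\bar w_1\bar w_2\bar w_3=1$ then, with indices modulo $3$,
\begin{equation}\label{eq:tripod}
w_i=b_i\,p_i\,c_i\,p_{i+1}^{-1}\,d_i,\qquad \bar d_i\bar b_{i+1}=1,\qquad \bar c_1\bar c_2\bar c_3=1,
\end{equation}
where the $b_i,c_i,d_i$ are words of bounded length in $B$-letters.
\end{enumerate}
\end{lem}
\begin{proof}
Multiply the entries of a legal word, including its contexts, to obtain $g$. A shortest cancelling subword of this product would be narrow. By Lemma \ref{lem:levels}(ii) it would then lie within one window, which is impossible. So the product is minimal. Apply Lemma \ref{lem:levels}(iii) to the product of the entries of a window, once inside the element from which the window came and once inside $g$. As $r$ is large, this shows that the centres are consecutive levels of $g$. This proves (i).

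For (ii) write $\bar w_i=h_i\circ h_{i+1}^{-1}$. Let $p_i$ be the word of windows centred at the levels of $h_i$ other than the first and last $\kappa+r$. By Lemma \ref{lem:levels}(iii) it occurs in $w_i$ and in $w_{i-1}^{-1}$, after prefixes of the same value. If $p_i$ is empty, take $b_i$ and $d_{i-1}$ empty. The remaining subwords have bounded length by Lemma \ref{lem:levels}(i) and (ii).
\end{proof}

\subsection{Adjoining Free Letters}

Let $T$ be a countable set and $\tB=B*F(T)$. Infinitely many elements of $T$ are declared \emph{neutral}. Each of the others has a \emph{type}, which is a $B$-letter, and a \emph{priority}, which is a natural number; every combination occurs infinitely often. The letter $t^{-1}$ has the inverse type and the same priority. Elements of $T^{\pm1}$ are \emph{$T$-letters}. A legal word \emph{fits} an adjacent $T$-letter if it remains legal on adjoining the type of that letter. Nothing fits a neutral letter.

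The \emph{canonical word} $\omega(g)$ of $g\in\tB$ is obtained from the free product normal form by writing each non-trivial $B$-syllable as a legal word, each end of which either is free or fits the adjacent $T$-letter. We make both ends fit if possible. Failing that we make one end fit, preferring the letter of higher priority. Failing that both ends are free. Ties are broken by a fixed rule which depends only on the syllable and the two types, and respects inversion. Thus $\omega(g^{-1})=\omega(g)^{-1}$.

By Lemma \ref{lem:legal}(ii), legal words of the same value differ only boundedly near their ends. So the two ends of a long syllable are chosen independently, each fits whenever it can, and whether it can is decided by boundedly many letters at that end. Fix a constant much larger than these bounds. Call a word \emph{normal} if each of its subwords of at most this length is a subword of a canonical word. In a normal word, syllables between two $T$-letters are written canonically, and so is every end of a long syllable which adjoins a $T$-letter.

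\begin{prop}\label{prop:words}
\begin{enumerate}[(i)]
\item A non-empty normal word has non-trivial value.
\item Any three normal words with $\bar w_1\bar w_2\bar w_3=1$ decompose as in \eqref{eq:tripod}. In particular, normal words of equal value differ only by bounded words in $B$-letters at their ends.
\item In a canonical word $w$, replace the $T$-letters by letters of the same type and priority (neutral ones by neutral ones). Replace some $B$-letters $\varepsilon$ by $T$-letters of type $\varepsilon$, with priority exceeding all priorities in $w$. If no subword $tt^{-1}$ arises, the result is canonical.
\item Canonical words separated by neutral letters form a canonical word, if no subword $tt^{-1}$ arises.
\end{enumerate}
\end{prop}
\begin{proof}
Parts (i) and (iv) are immediate.

(ii) The $T$-letters cancel in pairs, which form three legs. Between consecutive $T$-letters of a leg the two words agree. There remain three central syllables with product $1$, and two mutually inverse syllables at the outer end of each non-empty leg. Apply Lemma \ref{lem:legal}(ii) to these, absorbing short common subwords into the $b_i,c_i,d_i$. Suppose that two syllables adjoining the same $T$-letter of a leg have a long common subword $p$. If one fits that letter then, by splicing at $p$, the other can be made to fit, and so does fit. Their contexts at this end therefore agree, and by Lemma \ref{lem:legal}(i) they agree as far as $p$.

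(iii) The new letters cut each syllable $m$ into parts which fit them. It is enough to consider the first part $m_1$, when its left end is free. If some legal word of value $\bar m_1$ fitted at both ends, splicing it into $m$ would make the left end of $m$ fit without changing the right end. This contradicts the choice of $m$. Hence $m_1$ is the word selected by priority.
\end{proof}

\section{Patterns}\label{sec:patterns}

\subsection{Diagrams}

Let $a$ be a finite tuple in $\tB^*$. We view the canonical words of its entries as subdivided intervals with oriented, labelled edges. Each $B$-letter is also viewed as a separate one-edge word, called a \emph{constant}. A \emph{segment} is a subpath of a word, read in either direction. A \emph{repeat} is a pair of segments with the same label; it \emph{matches} their corresponding edges and points.

\begin{defn}
A \emph{pattern} on $a$ is an internal equivalence relation on the edges of the words of $a$ and the constants, which respects inversion and relates only edges with the same label. A class containing a constant is \emph{frozen}.

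A \emph{diagram} over $a$ consists of the words of $a$, finitely many constants, finitely many auxiliary words (not necessarily reduced), and finitely many repeats among all these, called \emph{bands}. Its bands generate an equivalence relation, which restricts to a pattern on $a$. Patterns obtained in this way are \emph{tame}.
\end{defn}

We use one symbol for a diagram and its pattern. The \emph{size} of a diagram is the number of its words and bands. Patterns are ordered by inclusion, and the join $P\vee P'$ of tame patterns is tame.

In a diagram the ends of words and of bands are \emph{marked}. Further points can be marked by adding bands of length zero. Points equivalent to marked points are \emph{singular}, and an \emph{arc} is a segment between consecutive singular points. Every constant counts as an arc. Bands carry arcs to arcs, so two edges are equivalent exactly when they occupy the same place in equivalent arcs.

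\begin{lem}\label{lem:arcs}
A segment containing a singular point is equivalent to a segment containing a marked point. There are finitely many classes of arcs. For each arc $e$ there are finitely many classes of \emph{returns} to $e$, that is, of segments $e^{\pm1}ge^{\pm1}$ in which $g$ contains no arc equivalent to $e^{\pm1}$.
\end{lem}
\begin{proof}
Move the singular point to a marked point by a chain of bands. So long as the segment contains no marked point, it lies within the band being used and moves with it. Only finitely many arcs, and returns to $e$, contain a marked point.
\end{proof}

\begin{lem}\label{lem:period}
Suppose given finitely many segments of length at most $k\ell$, with $k$ finite and $\ell\ge1$. Then finitely many bands generate all the repeats which contain a repeat of length $\ell$ lying within the given segments.
\end{lem}
\begin{proof}
Cut the segments into blocks of length $b=\lceil\ell/2\rceil$, with shorter remainders. It suffices to treat the maximal repeats which match a fixed block with its occurrences in a fixed segment. Divide these occurrences into finitely many groups, with starting points at most $b/2$ apart in each group. A group with one member needs one band.

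For a larger group the block has least period $p\le b/2$ and, by the Fine--Wilf theorem, the occurrences differ by multiples of $p$. Let $I$ and $J$ be the maximal $p$-periodic segments containing the block and the occurrences respectively. A repeat of this group stays within $I$ and $J$ unless it aligns their left ends or their right ends. So it is enough to take these two exceptional repeats, one further repeat of the group, and the shifts by $p$ on $I$ and on $J$.
\end{proof}

For a pattern $P$ let $\Phi(P)$ be the free product of $B^*$ with the free group on the non-frozen classes, inverse classes being inverse generators. Reading frozen edges by their values, the words of $a$ define a tuple $a_P$ in $\Phi(P)$. There is an \emph{evaluation} homomorphism $\Phi(P)\to\tB^*$, which fixes $B^*$ and sends $a_P$ to $a$.

Suppose that only finitely many constants are $P$-equivalent to other edges, and choose a finite set of constants including these. Join these constants and the words of $a$ as loops at one base point, and identify equivalent edges, to obtain a graph $\Lambda(P)$. We enlarge the set of constants without comment when comparing several patterns. The group $\pi_1\Lambda(P)$ is a free factor of the free group $F(P)$ on the edges of $\Lambda(P)$. We say $P$ has \emph{finite rank} if $\pi_1\Lambda(P)$ does. Tame patterns have finite rank, by Lemma \ref{lem:arcs}. If $P$ has finite rank then, since the words are reduced, $\Lambda(P)$ is a union of finitely many intervals with disjoint interiors, each traced by a segment.

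\subsection{Congruences}\label{sec:cong}

Fix a countable elementary submodel $\cN\prec\cU$ containing $a$, and let $\cC$ be the countable directed set of diagrams over $a$ which belong to $\cN$. Two edges are \emph{congruent} if they are equivalent in some $C\in\cC$. A repeat or a pattern is a \emph{congruence} if it relates only congruent edges. By saturation it is then contained in a single $C\in\cC$.

A point is \emph{special} if it is singular in some $C\in\cC$ or is an end of a constant, and an edge is special if its ends are. Each class of $C$-arcs in the words of $a$ has a representative in $\cN$. Hence points at finite distance from special points are special, and special edges with the same label are congruent.

A set of edges is \emph{$\ell$-fine} for a diagram if each of its edges lies in an arc of length at most $\ell$.

\begin{lem}\label{lem:fine}
Let $\Sigma\in\cN$ be a set of edges of the words of $a$ which is $\ell$-fine for some diagram. Neither the diagram nor $\ell$ need belong to $\cN$. Then $\Sigma$ is $\ell$-fine for some $C\in\cC$. Every repeat of length at least $\ell/2$, whose segments lie in $\Sigma$ or are constants, is a congruence.
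\end{lem}
\begin{proof}
Let $\ell_0\le\ell$ be least such that $\Sigma$ is $\ell_0$-fine for a diagram of the given size. By elementarity $\ell_0\in\cN$, and this is witnessed by some $C\in\cC$. Marking midpoints of arcs makes $\Sigma$ $\ell_1$-fine, where $\ell_1=\lceil\ell_0/2\rceil$. A segment of length $\ell_1$ in $\Sigma$ then contains a singular point, so is $C$-equivalent to a segment within $\ell_1$ of a marked point. Lemma \ref{lem:period}, applied in $\cN$, shows that all repeats of length $\ell_1$ in $\Sigma$ are congruences. Longer repeats are covered by these. If a constant is involved then $\ell\le2$, and all the edges concerned are special.
\end{proof}

For $C\in\cC$, a \emph{$C$-word} is a word factorised into copies of $C$-arcs of the words of $a$ and of finitely many constants, such that in some diagram every copy is equivalent to the arc it copies. This \emph{linking diagram} need not belong to $\cN$. Congruence of edges and speciality of points make sense in $C$-words. A $C$-word is a $C'$-word for each larger diagram $C'\in\cC$.

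A repeat between segments of $C$-words is \emph{anchored} if it matches two special points or two congruent edges. If a repeat is cut in two and one non-empty part is a congruence, the other part is anchored. Indeed, after a pair of congruent edges either both points are special or the next edges are congruent.

\begin{prop}\label{prop:anchor}
Every anchored repeat between segments of $C$-words is a congruence.
\end{prop}
\begin{proof}
\emph{Step 1: both segments lie in the words of $a$.} Enlarge $C$, follow a common arc to its ends if necessary, and treat the two directions separately. We may then assume that both segments start at $C$-singular points. Write them as $\mu\,g'[0,L]$ and $\nu\,g[0,d+L]$. Here $\mu,\nu$ are unions of arcs, $d=|\mu|-|\nu|\ge0$, and $g,g'$ are arcs, which we identify with their representatives in $\cN$. If $\mu$ is empty, the repeat is part of the longest common prefix of $g$ and $g'$, which is a band in $\cN$.

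Otherwise let $\ell\le|\mu|$ be the greatest length of an arc in $\mu$ or $\nu$, and let $\Sigma$ be the union of all arcs of length at most $\ell$. Call the labels of segments in $\Sigma$, and the empty word, \emph{$\Sigma$-words}. Add to $\Sigma$ all occurrences of the longest prefixes of $g$ and $g'$ which are products of two $\Sigma$-words. The resulting set $\Sigma^+$ lies in $\cN$, and is $\ell$-fine once four bands are added.

Let $q$ and $q'$ be the lengths of the longest prefixes of $g$ and $g'$ which are $\Sigma$-words. Then $d\le q$. If $L\le q'$, both segments lie in $\Sigma^+$ and Lemma \ref{lem:fine} applies. If $L>q'$, that lemma still deals with the part of the repeat along $\mu$. It remains to consider $g[d,d+L]=g'[0,L]$, and maximality of $q'$ gives $q-d\le q'$. If $q'=0$ then $d=q$, and we have part of a band in $\cN$. Otherwise we have an extension of a repeat of length $q'$ lying within $g'[0,q']$ and the $q'$-neighbourhood of the point $q$ of $g$. Apply Lemma \ref{lem:period} in $\cN$.

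\emph{Step 2: a segment $I$ of $a$ is matched with a union $J$ of complete copies.} We show that the repeat is a congruence provided only that $I$ contains a special point. Use induction on the number of classes of arcs copied in $J$. Let $f$ be the longest of them, of length $\ell\in\cN$. Then $I$ is $\ell$-fine for the diagram formed from $C$, a linking diagram and the repeat.

Choose $C'\in\cC$ with a singular point in $I$. Then $I$ consists of a suffix of a $C'$-arc, some complete $C'$-arcs and a prefix of a $C'$-arc. Extend the prefix and the suffix, within their arcs, as far as they remain $\ell$-fine for some diagram of a fixed, sufficiently large, finite size. The extensions belong to $\cN$. Hence all occurrences of these extensions, of the complete arcs and of $f$ form a set $\Sigma\in\cN$ which is $\ell$-fine for some diagram. By Lemma \ref{lem:fine} the repeat is a congruence along every copy of $f$. Each remaining part of $I$ has a special end, and induction applies.

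Steps 1 and 2 together prove the proposition whenever one of the segments lies within a single copy. Step 1 handles the partial copies at the ends of the other segment, and Step 2 handles its complete copies.

\emph{Step 3: the general case.} Use induction on the number of classes of arcs whose copies meet the two segments. Let $f$ be the longest. A complete copy of $f$ in one segment is matched with a suffix of a copy, a union $J$ of complete copies, and a prefix of a copy; any of these may be empty. The point $\lfloor|f|/2\rfloor$ of $f$ is special. If it is matched with a point of $J$, then Step 2 shows that the repeat along $f$ is anchored. Otherwise the suffix or the prefix has length at least $|f|/2$, and Lemma \ref{lem:fine} gives the same conclusion. So the repeat is a congruence along every complete copy of $f$.

Each remaining part is anchored, and meets copies of $f$ only at its ends. The case already proved and the inductive hypothesis carry the congruence across it.
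\end{proof}

Let $\Phi_\infty$ be the direct limit of the groups $\Phi(C)$, $C\in\cC$. Call an element of $\Phi_\infty$ \emph{regular} if it is represented by a normal $C$-word, for some $C$.

\begin{cor}\label{cor:regular}
The regular elements form a subgroup, on which evaluation is injective. Each of them is represented by a $C$-word which is canonical.
\end{cor}
\begin{proof}
Let $w_1,w_2$ be normal $C$-words, let $w_3=\omega((\bar w_1\bar w_2)^{-1})$, and decompose as in \eqref{eq:tripod}. The two copies of $p_2$ start at finite distance from ends of words, so by Proposition \ref{prop:anchor} they are congruent.

Their other ends are special. For otherwise $w_1^{-1}$ and $w_2$ would continue to agree beyond $p_2$, along a word $k$ longer than $c_1$ and $c_2$. Then $w_3$ would have a non-empty subword of value $\bar k^{-1}\bar c_2\bar c_3\bar c_1\bar k=1$, contrary to Proposition \ref{prop:words}(i).

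So the edges of $b_i,c_i,d_i$, for $i=1,2$, are special, and are frozen in some $C'\in\cC$. Regard $b_3,c_3,d_3$ as words in constants. For large $C'$, the word $w_3$ is a $C'$-word and $w_1w_2w_3=1$ in $\Phi(C')$. This proves closure under products. Taking $w_2$ empty gives the other assertions.
\end{proof}

\subsection{Triangular Patterns}

The main result of this subsection is Proposition \ref{prop:tri}. It says that, after a suitable congruence has been imposed, an arbitrary tame pattern changes the group carrying $a$ only by adding a free factor.

\begin{defn}
Let $R\le P$ be patterns, where $R$ is a congruence of finite rank. We call $R$ \emph{triangular in} $P$ if the following holds. There are special edges $p_1,\dots,p_n$ of $\Lambda(R)$ whose removal leaves a forest, and each tree has a special root, the base point being one of the roots. Let $f_i=u_ip_iv_i$, where $u_i,v_i$ are the paths in the forest joining $p_i$ to the roots. Then no edge of $f_i,\dots,f_n$, other than the displayed $p_i$, is $P$-equivalent to $p_i^{\pm1}$.
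\end{defn}

In this situation, replacing $p_1,p_2,\dots$ in turn by $f_1,f_2,\dots$ gives a new basis of $F(P)$. The constants, being loops, are among the $f_i$. Also $\pi_1\Lambda(R)$ is the fundamental group of the finite graph with the roots as vertices and the $f_i$ as edges. Therefore
\begin{equation}\label{eq:factor}
\pi_1\Lambda(R)\ \text{embeds as a free factor of}\ F(P).
\end{equation}
Triangularity passes to any pattern between $R$ and $P$. For a pattern $P$ on a tuple extending $a$ it refers to the restriction of $P$ to $a$, and \eqref{eq:factor} still holds.

\begin{prop}\label{prop:tri}
Let $D$ be a tame pattern on $a$ and $R_0\le D$ a congruence of finite rank. There is a congruence $R\ge R_0$ which is triangular in $D\vee R$. Moreover $D\vee R$ is generated by $D$ and finitely many bands which are congruences.
\end{prop}
\begin{proof}
We enlarge $R$, starting from $R_0$, and shrink a subgraph $\Xi\subseteq\Lambda(R)$, starting from the whole graph. Throughout, $R$ is a congruence of finite rank, and $\Xi$ consists of the base point and finitely many images of segments. We keep a diagram for $D\vee R$. Two operations are performed alternately.

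\emph{Tightening.} For each component of $\Xi$ choose finitely many loops which generate its fundamental group, each a product of finitely many segments. Use the base point for the component containing it. If the labels of two consecutive segments cancel, the cancelling parts form a repeat whose segments start at one vertex of $\Lambda(R)$. This repeat is anchored, so it is a congruence by Proposition \ref{prop:anchor}. Add it to $R$ and to the diagram. The effect on the graphs is a sequence of folds.

After finitely many such additions all the loops have reduced labels. In each component not containing the base point, if a non-trivial loop remains, reduce it cyclically in the same way. Then conjugate the other loops to its new origin and reduce them again. Replace $\Xi$ by the union of the reduced loops and the base point. This union carries all the fundamental groups, so we have only deleted hanging trees and components which are trees. Now at each vertex of $\Xi$, other than the base point, there start two edges with different labels. If $\Xi$ is a point we stop.

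\emph{Deleting an edge.} Write $\Xi$ as a finite union of intervals with disjoint interiors, each traced by a segment, and mark the ends of these segments in the diagram. Let $e$ be a longest arc in these segments, of length $\ell$. Choose $C\in\cC$ containing $R$, and let $\Sigma\in\cN$ be the union of those $C$-arcs of $a$ whose classes contain an edge of $\Xi$. After tightening, the image of $\Xi$ in $\Lambda(C)$ contains the whole of each such arc. Hence every edge of $\Sigma$ is $C$-equivalent to an edge of one of our segments, and $\Sigma$ is $\ell$-fine for the union of the two diagrams.

Within our segments identify all arcs equivalent to $e^{\pm1}$, and all equivalent returns to $e$. By Lemma \ref{lem:fine} these identifications are congruences. Add them to $R$. This leaves $D\vee R$ unchanged, and the rank remains finite by Lemma \ref{lem:arcs}. By Lemma \ref{lem:fine} again, $e$ contains a special point and therefore a special edge $p$. No other edge of $\Xi$ is now $(D\vee R)$-equivalent to $p$. Delete $p$ from $\Xi$.

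To see that the process stops, let $W$ be the image of $\Xi$ in $\Lambda(D\vee R)$. Give the base component of $W$ the weight $2b$, and each other component the weight $\max(2b-1,0)$, where $b$ is the first Betti number of the component. The total weight is finite. It is not increased by folding or by passing to a subgraph. After tightening, no vertex of $W$ other than the base point has valency less than two. So the deletion of any edge, separating or not, decreases the weight.

Let $p_1,\dots,p_n$ be the deleted edges, and let $\Xi_i$ be the image, in the final graph, of $\Xi$ just before $p_i$ was deleted. Later identifications involve only edges of $\Xi_i\setminus p_i$. So $p_i$ remains inequivalent to all other edges of $\Xi_i$, and the deleted trees remain trees, attached at no more than one point. Hence the complement of the $p_i$ is a forest, each of whose trees meets each $\Xi_i$ in a connected or empty set. As root of a tree not containing the base point, take an end of the last $p_j$ which touches it. Then $f_i$ lies in $\Xi_i$, and $R$ is triangular.
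\end{proof}

\section{First-Order Formulas}

\subsection{Certificates}

Let $\fS$ be a structure with finitely many sorts, equipped with finitely many maps $\iota$ from its sorts to $S$, all definable in $\mathrm{HF}$. For a group $L$ containing $B$, write $L[\fS]$ for the structure consisting of $L$, $\fS$ and these maps. In this subsection formulas are those of $\tB^*[\fS^*]$, with parameters from $\fS^*$.

A tuple in an internal free product of $B^*$ and a free group, such as $\Phi(P)$, is said to satisfy a formula if it does so when a basis of the free group is identified with a subset of $T^*$. Automorphisms of $\tB^*$ fixing $B^*$ preserve formulas. So satisfaction is independent of the identification and of the basis, and is unchanged by adding a free factor.

\begin{thm}\label{thm:cert}
For each formula $\varphi$ and each tuple $a$ in $\tB^*$ there is a tame pattern $D$ on $a$ such that, for every pattern $P\ge D$, the tuple $a_P$ satisfies $\varphi$ if and only if $a$ does.
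\end{thm}

We call $D$ a \emph{certificate}. The inductive step needs three lemmas, for which we fix the following data. Take $\cN$ and $\cC$ as in Section \ref{sec:cong}, and let $P_\infty$ be a pattern on $a$ containing every $C\in\cC$. By Proposition \ref{prop:words}(iii) we can realise $a_{P_\infty}$ as a tuple $a'$ in $\tB^*$ whose canonical words are those of $a$, with each non-frozen class relabelled by its own new $T$-letter. Each edge thus has a \emph{lower} label, in $a$, and an \emph{upper} label, in $a'$. Let $y\in\tB^*$ and $z=(a',y)$. For patterns on $z$ we write $\Phi_z$, $\Lambda_z$ and $F_z$.

Congruences respect upper labels, so they are patterns on $z$. Relabelling auxiliary words shows that each $C\in\cC$ is tame on $z$. Conversely, a diagram over $z$ becomes a diagram over $a$, inducing the same relation on the edges of $a$, when each new letter is changed back to its lower label. Proposition \ref{prop:tri} therefore applies to tame patterns $D$ on $z$, and $D\vee R$ is again tame on $z$.

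Let $R$ be triangular in a pattern $D$ on $z$. Write $\Psi(R)$ for the free product of $B^*$ with the free group on the non-constant $f_i$. It embeds in $\Phi_z(D)$, and it maps to $\Phi_\infty$ because $R$ is a congruence.

\begin{lem}\label{lem:short}
Let $D$ be tame. If $\sigma\in\Psi(R)$ is equal in $\Phi_z(D)$ to a product of finitely many segments, then its image in $\Phi_\infty$ is regular.
\end{lem}
\begin{proof}
We make two remarks. First, $u_i,p_i,v_i$ are regular. Each is a path in some $\Lambda(C)$, with singular ends, made of finitely many segments. The junctions can be slid along arcs to singular points, and Corollary \ref{cor:regular} applies.

Second, a $C$-word whose upper label is normal has normal lower label. A finite subword containing no special point is a copy of a segment of $a$. A finite subword containing a special point consists of special edges, so its two labels differ by an injective renaming of $T$-letters which preserves types and priorities.

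Let $\Psi_i$ be generated by $B^*$ and $f_i,\dots,f_n$. We prove the lemma for $\sigma\in\Psi_i$ by descending induction on $i$. By Proposition \ref{prop:words}(i), two edges of one segment cannot cancel in $\Phi_z(D)$. If edges of two different segments cancel, we may delete them and everything between them without increasing the number of segments. Minimising total length, we may thus assume that no non-frozen edge of the product cancels.

If $\sigma\in B^*$, all the segments are then frozen. They are normal $C$-words in the constants, linked by $D$, and so $\sigma$ is regular.

Now let $\sigma\in\Psi_i$, with $f_i=upv$ non-constant. Display the edges equivalent to $p^{\pm1}$ in the product, as $g_0p^{\pm1}g_1\cdots p^{\pm1}g_m$, and substitute $p=u^{-1}f_iv^{-1}$. By uniqueness of normal forms with respect to the free generator $f_i$, the coefficients lie in $\Psi_{i+1}$. A typical coefficient is $v^{-1}g_ju^{-1}$. Each is a product of finitely many segments, so has regular image by induction. Hence the image of $\sigma$ is $\gamma_0p^{\pm1}\gamma_1\cdots p^{\pm1}\gamma_m$, where $\gamma_j$ is regular and has the same upper value as $g_j$.

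As there are finitely many segments, it suffices to treat the part $w$ of one segment running from its first to its last $p^{\pm1}$. Mark the ends of $p$. By Lemma \ref{lem:arcs}, the returns to $p$ in $w$ fall into finitely many classes. For each class represent $\gamma_j$ by a canonical $C$-word. Its upper label is canonical, by Proposition \ref{prop:words}(iii), and so differs from the word $g_j$ only by finitely many $B$-letters at the ends. Treating these as constants, we see that $g_j$ is the upper label of a $C$-word representing $\gamma_j$, for large $C$. So $w$ is the upper label of a $C$-word which represents the required element, and is linked by $D$ and finitely many other diagrams. By the second remark this element is regular.
\end{proof}

\begin{lem}\label{lem:stable}
Let $D_0$ be a tame pattern on $z$. There are a tame pattern $D_1\ge D_0$ and a congruence $R_1$, triangular in $D_1$, with the following property. Write $A_1=\pi_1\Lambda(R_1)$ and $\pi_1\Lambda_z(D_1)=A_1*E$. Then for each congruence $R_2\ge R_1$ which is triangular in $D_1\vee R_2$, the natural map
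\[
\pi_1\Lambda(R_2)*E\longrightarrow\pi_1\Lambda_z(D_1\vee R_2)
\]
is an isomorphism.
\end{lem}
\begin{proof}
The group $\pi_1\Lambda_z(D\vee R)$ is generated by the images of $\pi_1\Lambda_z(D)$ and $\pi_1\Lambda(R)$. Indeed, a loop lifts to $\Lambda_z(D)$ except for jumps between points of $a$ which are identified in $\Lambda(R)$. Each jump is corrected by the loop of $\Lambda(R)$ formed from the prefixes ending at those points.

For $R\le D$ let $Q(D,R)$ be the quotient of $\pi_1\Lambda_z(D)$ by the normal closure of the image of $\pi_1\Lambda(R)$. By the above, $Q(D,R)$ maps onto $Q(D\vee R',R')$ whenever $R'\ge R$. Consider all pairs with $D\ge D_0$ tame and $R\le D$ a congruence of finite rank. Choose one for which the greatest rank $m$ of a free quotient of $Q(D,R)$ is least, and apply Proposition \ref{prop:tri} to obtain $(D_1,R_1)$. By \eqref{eq:factor} we have a decomposition $A_1*E$, and $E\cong Q(D_1,R_1)$ has rank exactly $m$.

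Given $R_2$, choose $C\in\cC$ containing it. There are surjections
\[
E\to Q(D_1\vee R_2,R_2)\to Q(D_1\vee C,C).
\]
By minimality the last group maps onto a free group of rank $m$. Free groups of finite rank are Hopfian, so both maps are isomorphisms. By \eqref{eq:factor}, the target of the map in the statement is then the free product of $\pi_1\Lambda(R_2)$ and a free group of rank $m$. That map is thus a surjection between free groups of equal finite rank, and so is an isomorphism.
\end{proof}

Fix such $D_1$ and $R_1$. Mark the ends of the segments which make up the $u_i,p_i,v_i$, and let $F_1$ be the free group on the arcs of $\Lambda_z(D_1)$. It has finite rank, and $A_1*E$ is a free factor of it. Replace each $p_i$ by $f_i$ in its basis. Then choose a maximal tree in the graph with edges $f_i$, and replace each $f_i$ outside the tree by the corresponding based loop. This gives a basis adapted to a decomposition
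\[
F_1=A_1*F(t_1,\dots,t_s).
\]
Let $y_0$ be the reduced word for $y$ in this basis.

Call an element of $F_1$ \emph{short} if it is a product of finitely many segments with singular ends. \emph{Every subword of $y_0$ is short.} Indeed, in the basis of arcs all prefixes of the reduced word of a short element are short. This property survives each of our changes of basis $x'=uxv$, where $u,v$ are short and do not involve $x$, because a new prefix is an old prefix times a prefix of $(u^{-1}x'v^{-1})^{\pm1}$.

For a pattern $P\ge R_1$ on $a$, let $y_P$ be the image of $y_0$ in $\Phi(P)*F(t_1,\dots,t_s)$. Identify the $t_j$ with neutral letters not occurring in $a$. Let $y^\flat\in\tB^*$ be obtained from $y_0$ by evaluating $A_1$ with the lower labels.

\begin{lem}\label{lem:descent}
For each tame pattern $D$ on $(a,y^\flat)$ there is a tame pattern $D'\ge R_1$ on $a$ such that, for all $P\ge D'$, we have $(a_P,y_P)=(a,y^\flat)_{\widehat P}$ for some pattern $\widehat P\ge D$.
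\end{lem}
\begin{proof}
Apply Corollary \ref{cor:regular} with $z$ in place of $a$, and with a countable elementary submodel containing $z$ and $D_1$ in place of $\cN$. Short elements are regular in that setting. So each subword of $y_0$ whose value, read in the labels of $z$, is trivial becomes trivial in $\Phi_z(D^+)$ for some tame $D^+\ge D_1$ in that submodel. By saturation one $D^+$ serves for all such subwords. By Proposition \ref{prop:tri} we may assume that a congruence $R^+\ge R_1$ is triangular in $D^+$.

Reduce the image of $y_0$ in $\Psi(R^+)*F(t_1,\dots,t_s)$. Each non-trivial syllable $\sigma\in\Psi(R^+)$ of the result is equal in $\Phi_z(D^+)$ to a subword of $y_0$. By Lemma \ref{lem:short} its image in $\Phi_\infty$ is regular. This image is non-trivial, for otherwise the upper value of $\sigma$ would be trivial, and so $\sigma=1$ by the choice of $D^+$. By Corollary \ref{cor:regular} the lower value of $\sigma$ is non-trivial too. Hence $\omega(y^\flat)$ consists of the canonical words of these lower values, separated by the letters $t_j^{\pm1}$.

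By Corollary \ref{cor:regular} and saturation there is one $C\in\cC$, containing $R^+$, with two properties. Syllables with equal or inverse lower values are equal or inverse in $\Phi(C)$. And the edges of the canonical word of each syllable can be assigned to edges of $a$ or to constants, with the same labels, so that the word represents the syllable in $\Phi(C)$. Choose assignments which depend only on the word and respect inversion.

Cut all the words of a diagram for $D$ into \emph{blocks} at the letters $t_j^{\pm1}$. Let $\mathcal L$ be the finite set of labels of the blocks which contain a marked point. It includes the words of $a$. A band matches letters $t_j^{\pm1}$, and complete blocks with equal labels, apart from at most two end pieces. These lie in blocks with labels in $\mathcal L$.

Each syllable word in $\mathcal L$ is regular so, enlarging $C$, we may take its assignment to come from a $C$-word. Form a diagram $D'$ over $a$ from $C$, one copy of each word in $\mathcal L$, the end pieces as bands, and linking diagrams for these finitely many $C$-words.

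Let $P\ge D'$. Define $\widehat P$ by giving each edge in a syllable of $y^\flat$ the $P$-class of its assigned edge, and making one class for each $t_j$. Then $(a,y^\flat)_{\widehat P}=(a_P,y_P)$. These classes extend to the auxiliary words of $D$, in a way depending only on the label of a block and the position in it. For labels in $\mathcal L$ use the diagram $D'$, for other syllable words use the assignments, and for all remaining labels use new classes. Every band of $D$ respects the extended classes. So $\widehat P\ge D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cert}]
Use induction on $\varphi$. We may take the atomic formulas involving group variables to be $x_1x_2x_3=1$ and $x=\iota(b)$. If such a formula fails for $a$ then, by evaluation, it fails for every $a_P$. If $a_1a_2a_3=1$, take the three bands $p_i$ of \eqref{eq:tripod} and freeze the $b_i,c_i,d_i$. If $a_1=\iota(b)$, freeze the finite word $\omega(a_1)$. Boolean combinations are handled by joins.

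Let $\varphi(x)=\exists y\,\psi(x,y)$. Suppose that $a$ satisfies $\varphi$, with witness $y$, and let $D$ be a certificate for $\psi$ at $(a,y)$. If $P$ contains the restriction of $D$ to $a$, then $P\vee D$ restricts to $P$. So $(a,y)_{P\vee D}$ provides a witness for $a_P$.

Suppose now that $a$ does not satisfy $\varphi$, and that no $C\in\cC$ is a certificate. By saturation there is a pattern $P_\infty$, containing all $C\in\cC$, such that $a'=a_{P_\infty}$ satisfies $\varphi$. Let $y$ be a witness and $D_0$ a certificate for $\psi$ at $z=(a',y)$. Construct $D_1$, $R_1$ and $y^\flat$ as above. We show that $(a,y^\flat)$ satisfies $\psi$, which is a contradiction.

Apply Lemma \ref{lem:descent} to a certificate for $\psi$ at $(a,y^\flat)$, to obtain $D'$. Let $D_2$ be the join of $D'$ and the restriction of $D_1$ to $a$. By Proposition \ref{prop:tri} some congruence $R_2\ge R_1$ is triangular in $P=D_2\vee R_2$, and hence also in $D_1\vee R_2$. Put $A_2=\pi_1\Lambda(R_2)$. Writing $F_1=A_1*E*E'$ and pushing out along $A_1\to A_2$, we have
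\[
A_2*F(t_1,\dots,t_s)=A_2*E*E'.
\]
The words of $z$ define a tuple $z_2$ in the factor $A_2*E$ of this group. The constants are part of a basis of $A_2$, so on replacing them by their values it makes sense to ask whether $z_2$ satisfies $\psi$.

By Lemma \ref{lem:stable}, $A_2*E$ is a free factor of $F_z(D_1\vee R_2)$, and there $z_2$ becomes $z_{D_1\vee R_2}$. Since $D_1\vee R_2\ge D_0$, the tuple $z_2$ satisfies $\psi$. By \eqref{eq:factor}, $A_2*F(t_1,\dots,t_s)$ is a free factor of $F(P)*F(t_1,\dots,t_s)$, and there $z_2$ becomes $(a_P,y_P)$. So this tuple satisfies $\psi$. By Lemma \ref{lem:descent}, so does $(a,y^\flat)$.

A quantifier over $\fS^*$ is treated by the same argument, with $y=1$ and with the witness as an extra parameter of $\psi$.
\end{proof}

\subsection{Two Elementary Substructures}

Let $w\in B$ be cyclically minimal, with $\alpha(w)$ connected and not narrow. Then $\|w^n\|\to\infty$, because the interval between two distant occurrences of a vertex in $w^n$ involves all of $\alpha(w)$. Apply Lemma \ref{lem:levels}(iii) to $w^n\circ w=w\circ w^n$. We obtain words $b,\zeta,d$, with $\zeta$ non-empty, and an integer $n_0$ such that for all large $n$
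\begin{equation}\label{eq:periodic}
\omega(w^n)=b\,\zeta^{\,n-n_0}d,\qquad \bar\zeta=\bar b^{-1}w\bar b.
\end{equation}
As $w$ is not conjugate to $w^{-1}$, the word $\zeta^{-1}$ occurs in no positive power of $\zeta$.

\begin{lem}\label{lem:generic}
Let $w$ be as above and let $g\in B$ not commute with $w$. There is $h\in\la w,g\ra^*$ with the following property. If $c$ is a tuple in $\tB$ and $t\in T$ does not occur in $c$, then $(c,h)$ and $(c,t)$ satisfy the same formulas with parameters in $\fS^*$.
\end{lem}
\begin{proof}
Apply \eqref{eq:tripod} to $g\cdot w^n$ and then to $w^n\cdot gw^n$. The cancelled parts have length bounded independently of $n$, since $\zeta^{-1}$ occurs in no positive power of $\zeta$. So for large $n$ the word $\omega(w^ngw^n)$ has a subword $\zeta e\zeta$ of value $\bar b^{-1}w^igw^j\bar b$. This value does not commute with $\bar\zeta$, so $\zeta e\zeta$ does not have period $|\zeta|$. For infinite $N$, the legal word
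\[
b\,\zeta^{N}e\,\zeta^{N+1}e\cdots e\,\zeta^{2N}d
\]
is the canonical word of an element $h\in\la w,g\ra^*$. Let $M$ be its length. Its long maximal periodic segments, apart from the first and last, have pairwise different lengths. So it has no non-trivial repeat of length $L=\lfloor M/k\rfloor$, for any finite $k$.

Take a certificate $D$ for a given formula at $(c,h)$. Add finitely many bands to freeze the $B$-letters of $c$ and to identify its equal $T$-letters. If there are $m$ marked points, the segments of length $L$ containing a singular point have at most $2m(L+1)$ labels, by Lemma \ref{lem:arcs}. For large $k$ this is less than $M-L$. Hence $\omega(h)$ contains an arc of length greater than $L$. This arc is not frozen, occurs only once in $h$, and does not occur in $c$. So an automorphism fixing $B^*$ carries $(c,h)_D$ to $(c,t)$.
\end{proof}

\begin{cor}\label{cor:elem}
$B[\fS]\prec\tB[\fS]$.
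\end{cor}
\begin{proof}
We use the Tarski--Vaught test. Take a witness in $\tB$, for a formula with parameters in $B[\fS]$, which involves as few elements of $T$ as possible. If it involves $t$, substitute for $t$ the element $h$ of Lemma \ref{lem:generic}, formed with $\alpha(w)=U$. The result is a witness in $\tB^*$ involving fewer elements of $T$. By transfer there is such a witness in $\tB$, a contradiction.
\end{proof}

Let $K$ be the set of elements of $\tB^*$ whose $B$-syllables have, all together, only finitely many distinct levels. By Lemma \ref{lem:legal} it is a subgroup, and it contains $S^*$.

\begin{cor}\label{cor:K}
$K[\fS^*]\prec\tB^*[\fS^*]$.
\end{cor}
\begin{proof}
Let $a$ be a tuple in $K$ and let $(a,y)$ satisfy $\psi$. Permuting $T^*$, we may assume that the $T$-letters of $a$ are neutral. Then $a$ involves finitely many distinct $B$-letters. Enlarge a certificate by freezing all $B$-letters of $a$ and identifying equal $T$-letters. For the resulting pattern $P$ we may write $(a,y)_P=(a,y')$. The $B$-syllables of $y'$ are values of legal words in finitely many $B$-letters. By Lemma \ref{lem:levels}(iii), their levels are centres of these letters or are determined by bounded initial or final subwords. So $y'\in K$, and the Tarski--Vaught test applies.
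\end{proof}

Let $B_0\le K$ be the group of elements $g\in B^*$ with $\|g\|$ finite.

\begin{lem}\label{lem:extend}
Let $A$ be a finitely generated abelian group, and $\theta$ an automorphism of $B_0\times A^*$ which preserves $A^*$ and $S^*\times A^*$. Then $\theta$ extends to an automorphism of $K\times A^*$.
\end{lem}
\begin{proof}
Define $\hat\theta$ on $K$ by fixing the $T$-letters and replacing each level $c$ of each syllable by $\theta(c)$. For a given element only finitely many distinct $c$ occur, so this is an internal product. By \eqref{eq:tripod}, $\hat\theta$ is a homomorphism. Extend it by $\theta$ on $A^*$. It is enough to show that it induces a bijection of $K$ modulo $A^*$. So assume that $A=1$. Then $\theta$ preserves $\|\cdot\|$.

Fix an element of $K$ and a large finite $L$. It has finitely many distinct syllables with fewer than $2L$ levels. Write every other syllable as $g=h_1\circ\dots\circ h_n$, where each $h_j$ consists of between $L$ and $2L$ levels. The $h_j$ take finitely many values. Put $k_j=\theta(h_j)$. By Lemma \ref{lem:norm},
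\[
\|k_jk_{j+1}\|\ge\|k_j\|+\|k_{j+1}\|-4,
\]
and so, by the same lemma, the part $q_j$ cancelled in this product has $\|q_j\|\le6$.

If the divisors $q_{j-1}^{-1}$ and $q_j$ of $k_j$ shared a letter, all letters outside them would commute with it, and then $\|k_j\|\le13$. So for large $L$ we have $k_j=q_{j-1}^{-1}\circ m_j\circ q_j$ with $\|m_j\|$ large, where $q_0=q_n=1$. A shortest cancelling subword is narrow, so $\hat\theta(g)=m_1\circ\dots\circ m_n$.

Split each $m_j$ as $m_j'\circ m_j''$ between two of its middle levels. By Lemma \ref{lem:levels}(iii) these splittings fall between levels of $\hat\theta(g)$, and the levels making up $m_j''m_{j+1}'$ depend only on $m_j$ and $m_{j+1}$. The same holds at the two ends. Hence $\hat\theta$ maps $K$ into $K$. Moreover the map built in the same way from $\theta^{-1}$ sends $\hat\theta(g)$ to $\prod\theta^{-1}(m_j)=\prod\theta^{-1}(k_j)=g$. By symmetry the two maps are mutually inverse.
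\end{proof}

\subsection{Types and the Lattice of Closed Sets}\label{sec:types}

We return to $G$. Let $\cF$ be a non-empty family of closed sets which contains every closed subset of each of its members. Let $\fS_\cF$ be the structure whose sorts are the groups $G(Y)$, $Y\in\cF$, with the inclusion maps and with names for the vertices.

The preceding results will be applied in the following way. Suppose that $Y=\cl(U)$, where $U$ is a component of $Y$ and $|U|\ge2$. The set $Z=Y\setminus U$ lies in $U^\perp=Y^\perp$. So $Z=Y\cap Y^\perp$ is closed, and $G(Y)=B\times G(Z)$ with $B=G(U)$ and $G(Z)$ abelian. Declare a subset of $U$ narrow if it lies in a proper closed subset of $Y$. This meets the requirements of Section \ref{sec:words}.

If $Y$ is maximal in $\cF$, let $\fA(L)$ be obtained from $\fS_\cF$ by replacing the sort $G(Y)$ by $L\times G(Z)$. Let $\fS$ consist of the other sorts, together with the projections $G(Y')\to G(Z)$ for closed $Y'\subsetneq Y$, and let the maps $\iota$ be the projections $G(Y')\to B$. Then $\fA(L)$ is interpreted in $L[\fS]$, uniformly in $L$. By Corollaries \ref{cor:elem} and \ref{cor:K},
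\begin{equation}\label{eq:chain}
\fS_\cF^*=\fA(B)^*\ \prec\ \fA(\tB)^*\ \succ\ \fA(K),
\end{equation}
where in $\fA(K)$ the factor $G(Z)$ and the other sorts are interpreted in $\cU$.

\begin{prop}\label{prop:types}
Finite tuples which have the same type in $\fS_\cF^*$ have the same type in $G^*$ over $G$.
\end{prop}
\begin{proof}
We add closed sets to $\cF$ one at a time, ending with $X$. By homogeneity it suffices to prove the following: if $Y$ is maximal in $\cF$, then each automorphism $\theta$ of $\fS_{\cF\setminus\{Y\}}^*$ preserves all formulas of $\fS_\cF^*$.

Let $M$ be the group of finite products of elements of the groups $G(Y')^*$, where $Y'\subsetneq Y$ is closed. We claim that $\theta$ extends to an automorphism of $M$. Let $g_1\cdots g_n=1$ with $g_i\in G(Y_i)^*$. Pair the letters of minimal forms, and let $g_{ij}$ be the product of those letters of $g_i$ which are paired into $g_j$. Since interlacing pairs commute,
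\[
g_i=g_{i,i-1}\,g_{i,i-2}\cdots g_{i,i+1},\qquad g_{ij}=g_{ji}^{-1},
\]
with indices modulo $n$. Also $\alpha(g_{ij})$ commutes with $\alpha(g_{kl})$ whenever the two pairs of factors interlace. The relation $g_1\cdots g_n=1$ is a formal consequence of these facts. The displayed equations hold within sorts, so $\theta$ preserves them. If two sets of vertices commute then so do their closures, so $\theta$ also preserves the commutations. The same applies to $\theta^{-1}$, and the claim follows.

If no component of $Y$ has closure $Y$, then $M=G(Y)^*$ and $\theta$ extends to an automorphism of $\fS_\cF^*$. If $Y=\cl(x)$ for a vertex $x$, then $G(Y)$ is abelian and $M=G(Y_0)^*$ for some $Y_0\subseteq Y$. In this case extend $\theta$ by the identity on $G(Y\setminus Y_0)^*$.

In the remaining case $Y=\cl(U)$ as above, and $M=B_0\times G(Z)^*$. By Lemma \ref{lem:extend}, $\theta$ extends to an automorphism of $\fA(K)$. The result follows from \eqref{eq:chain}.
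\end{proof}

\section{A Criterion for a Subgroup to be Definable}

The main result of the paper is the following.

\begin{thm}\label{thm:main}
A subgroup of $G$ is definable if and only if it is conjugate to a subgroup $H$ of finite index in a canonical quasiparabolic subgroup
\[
Q=\la w_1\ra\times\dots\times\la w_k\ra\times G(Y),
\]
written in standard form, such that the following conditions hold.
\begin{enumerate}
\item\label{c1} $\cl(\alpha(w_i))\cap\alpha(w_i)^\perp\subseteq Y$, for $i=1,\dots,k$.
\item\label{c2} $\cl(V)\subseteq Y$, for every component $V$ of $Y$.
\item\label{c3} $G(\cl(V))\le H$, for every component $V$ of $Y$ with $|V|\ge2$.
\end{enumerate}
Every such subgroup is defined by a positive existential formula.
\end{thm}

The conditions come from the next lemma, which shows that a definable subgroup must contain certain elements.

\begin{lem}\label{lem:contains}
Let $H$ be definable and let $V$ be a non-empty connected set. Let $H_V$ be the projection to $G(V)$ of $H\cap\bigl(G(V)\times G(V^\perp\setminus V)\bigr)$. Suppose that $H_V$ contains a cyclically minimal element $w$ with $\alpha(w)=V$.
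\begin{enumerate}[(i)]
\item $H$ contains a non-trivial power of $w$, and of each vertex of $\cl(V)\cap V^\perp$.
\item If $H_V$ does not centralise $w$, then $G(\cl(V))\le H$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $Y=\cl(V)$ and let $U$ be the component of $Y$ containing $V$. If $|V|\ge2$ we are in the situation of Section \ref{sec:types}, and $V$ is not narrow. Let $\cF$ consist of the closed subsets of $Y$ and of $V^\perp$. Put $W=Y\cup V^\perp$. Then $G(W)=G(U)\times G(W\setminus U)$, and $V^\perp\setminus V$ is disjoint from $U$.

(i) Let $wv\in H$ with $v\in G(V^\perp\setminus V)$. Take an automorphism $\sigma$ of $\cU$ which moves some integer $N$. Acting by $\sigma$ on $G(U)^*$, and by the identity on $G(W\setminus U)^*$, gives an automorphism of $\fS_\cF^*$. It sends $(w^N,v^N)$ to $(w^{\sigma N},v^N)$. By Proposition \ref{prop:types}, $w^{\sigma N}v^N\in H^*$, and so $w^{\sigma N-N}\in H^*$. By transfer $w^n\in H$ for some $n\ge1$.

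Now let $x\in(Y\cap V^\perp)\setminus V$. It is central in $G(Y)$. Define $q\colon G(Y)\to\ZZ$ as follows. If $|V|=1$, take the exponent sum of the vertex of $V$. Otherwise project to $B$ and count, in the canonical word, the occurrences of $\zeta$ minus those of $\zeta^{-1}$, with $\zeta$ as in \eqref{eq:periodic}. This is Brooks' construction \cite{Br}. By \eqref{eq:tripod}, $q$ induces a homomorphism $G(Y)^*\to\ZZ^*/\ZZ$. It vanishes on $\la x\ra^*$ and on $G(Y')^*$ for closed $Y'\subsetneq Y$, but not on $w^{nN}$ for infinite $N$.

The group $\ZZ^*/\ZZ$ is a rational vector space, and $\ZZ^*$ contains a copy of $\mathbb Q$. So we may compose to obtain a homomorphism $\chi\colon G(Y)^*\to\ZZ^*$ with $\chi(w^{nN})\ne0$. The map $g\mapsto gx^{\chi(g)}$ is an automorphism of $G(Y)^*$, which fixes the vertices and all the groups $G(Y')^*$ pointwise. Apply Proposition \ref{prop:types} to the family of closed subsets of $Y$. It gives $w^{nN}x^{\chi(w^{nN})}\in H^*$. By transfer, $H$ contains a non-trivial power of $x$.

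(ii) Here $|V|\ge2$, so $Y$ is maximal in $\cF$ and differs from $V^\perp$. Take $h\in H_V^*$ as in Lemma \ref{lem:generic}, and $v\in G(V^\perp)^*$ with $hv\in H^*$. Let $c\in G(Y)$. In $\fA(\tB)^*$ the pairs $(h,v)$ and $(t,v)$ have the same type, as do $(hc,v)$ and $(tc,v)$. The substitution $t\mapsto tc$ defines an automorphism of $\fA(\tB)^*$ which fixes the other sorts. Hence, by \eqref{eq:chain}, $(h,v)$ and $(hc,v)$ have the same type in $\fS_\cF^*$. By Proposition \ref{prop:types}, $hcv\in H^*$. As $c$ commutes with $v$, we conclude that $c\in H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $H$ be definable. After conjugation, the smallest parabolic subgroup containing $H$ is $G(W)$ for some $W\subseteq X$. For each component $V$ of $W$, the projection $H_V$ of $H$ lies in no proper parabolic subgroup of $G(V)$. By Lemma \ref{lem:MO}, after a further conjugation within $G(V)$, it contains a cyclically minimal element $w_V$ with $\alpha(w_V)=V$. This is also clear when $|V|=1$.

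If $H_V$ centralises $w_V$, let $Q_V$ be generated by the root of $w_V$; then $H_V\le Q_V$ by \eqref{eq:cent}. Otherwise let $Q_V=G(V)$. The product $Q$ of the $Q_V$ is a canonical quasiparabolic subgroup containing $H$. In its standard form, $Y$ is the union of those $V$ with $Q_V=G(V)$.

By Lemma \ref{lem:contains}, $H$ contains a subgroup of finite index in each $Q_V$. So $H$ has finite index in $Q$, and the same lemma gives condition \ref{c3}. A vertex with a non-trivial power in $Q$ belongs to $Y$, and $\cl(x)\subseteq x^\perp$ for each vertex $x$. Hence the lemma gives conditions \ref{c1} and \ref{c2} as well.

Conversely, suppose that the conditions hold. Consider the centralisers $C(C(w_i))$ and $G(\cl(V))$, where $V$ runs over the components of $Y$. Each is defined by finitely many equations. They commute pairwise and, by \eqref{eq:cent} and conditions \ref{c1} and \ref{c2}, their product is $Q$. Let $N$ be the product of the non-abelian ones and $A$ the product of the abelian ones. Then $N\le H$ by condition \ref{c3}, and $A$ is finitely generated and central in $Q$. If $n$ is the index of $H\cap A$ in $A$, then
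\[
\{ug^n: u\in N,\ g\in A\}
\]
is a subgroup of finite index in $H$, defined by a positive existential formula. So $H$, a finite union of its cosets, is defined by such a formula too.
\end{proof}

\begin{cor}
Every definable subgroup of $G$ is a finitely generated partially commutative group. It has finite index in a quasiparabolic subgroup which is a product of pairwise commuting centralisers, and it equals that subgroup if it is closed under taking roots. The derived subgroup of $G$ is definable only if $G$ is abelian.
\end{cor}
\begin{proof}
In the notation of the theorem, $H$ is the direct product of the groups $G(V)$ in condition \ref{c3} and a free abelian group of finite rank. The second statement follows from the proof above. Finally, a non-abelian definable subgroup contains a conjugate of a vertex. If $G$ is non-abelian then its derived subgroup is non-abelian, and contains no such element.
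\end{proof}

\begin{exam}\rm
Let $\Gamma$ consist of a triangle $a,b,c$, a vertex joined only to $a$, and a vertex joined only to $b$. Then $\{a\}$ and $\{b\}$ are closed, while $\cl(\{a,b\})=\cl(c)=\{a,b,c\}$. So $\la a,b\ra$ is definable, although it does not have finite index in any centraliser. The subgroups $\la c\ra$ and $\la ab\ra$ are not definable.
\end{exam}

\end{document}
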